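\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\mT}{\mathcal T}
\newcommand{\mS}{\mathcal S}
\newcommand{\PL}{\mathbf{PL}}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\tP}{\widetilde P}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\colim}{colim}

\begin{document}

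\title[Thompson-like groups of closed manifolds]{Thompson-like groups of closed manifolds and their finite presentability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every closed, connected, oriented PL manifold $M$ of dimension $n\ge2$ we attach a countable group $\mT(M)$ of homeomorphisms, containing all the orientation-preserving rational PL ones. It has a finitely generated simple normal subgroup $\mS(M)$, which is dense in $\Homeo_0(M)$ if $n\ne4$.

We prove that $\mT(M)$ is finitely presented if and only if the classifying space for oriented PL $M$-bundles has finite $2$-skeleton, and that $\mS(M)$ is finitely presented if and only if the PL homeomorphism group of $M$ has finitely generated fundamental group. With no hypothesis on $M$, the group $\mS(M)$ has a finitely presented central extension by this fundamental group.

As examples, $\mT(M)$ is finitely presented for every closed orientable $3$-manifold. The simple group $\mS(M)$ is finitely presented for the irreducible ones, and for smooth manifolds of even dimension at least six with finite fundamental group.
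\end{abstract}

\maketitle

\section{Introduction}

Thompson's group $T$ is finitely presented, simple, and dense in the group of orientation-preserving homeomorphisms of the circle \cite{CFP}. The search for groups that play the same role for other spaces has gone in several directions.

A first direction leads to the asymptotic mapping class groups of Funar--Kapoudjian \cite{FK}. Aramayona--Bux--Flechsig--Petrosyan--Wu \cite{ABFPW} defined them for Cantor manifolds of any dimension, and showed that they inherit finiteness properties from the mapping class groups of compact manifolds. However, these are groups of isotopy classes, and the space they naturally act on is a Cantor set. Brin's higher-dimensional Thompson groups \cite{Br} act on a Cantor set as well.

A second direction is to study groups of PL homeomorphisms of the manifold itself, as in the work of Calegari--Rolfsen \cite{CR}. Say that a subgroup of $\Homeo(M)$ is \emph{locally approximating} if every homeomorphism supported in the interior of a ball is a limit of elements of the subgroup supported in that ball; compare \cite{KN}. This is a feature which distinguishes $T$ from, say, a dense free subgroup. By Rubin's theorem \cite{Ru}, such a group determines $M$. This suggests the following:

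\begin{question}
Which closed manifolds carry a finitely presented, locally approximating group of homeomorphisms? When can it be chosen simple?
\end{question}

We are not aware of a published example in dimension three or more. In dimension three, we will prove:

\begin{theorem}\label{thm:intro}
Let $M$ be a closed, connected, oriented $3$-manifold. Then $\Homeo^+(M)$ has a dense, locally approximating, finitely presented subgroup. If $M$ is irreducible, then $\Homeo_0(M)$ has a dense, locally approximating, finitely presented simple subgroup.
\end{theorem}

This is a special case of a construction that applies in every dimension, and for which we determine exactly when the resulting groups are finitely presented. We now outline it.

\subsection*{The groups}
Throughout, $M$ is a closed, connected, oriented PL manifold of dimension $n\ge2$, realized as a simplicial complex with rational vertices in some Euclidean space. Let $\PL(M)$ be the simplicial group of orientation-preserving PL homeomorphisms of $M$, so that $B\PL(M)$ classifies oriented PL $M$-bundles. Let $P(M)$ be the countable group of those which are defined over $\Q$, and $P_0(M)$ the subgroup generated by its elements supported in balls.

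We will construct a group $\Lambda$ of compactly supported homeomorphisms of $\R^n$, each of which is PL away from a countable compact set. Placing a copy of $\Lambda$ in every ball of $M$, we generate a group $\Gamma(M)\le\Homeo_0(M)$, and we set
\[
\mT(M)=\Gamma(M)\cdot P(M),\qquad \mS(M)=[\Gamma(M),\Gamma(M)].
\]

\subsection*{Statement of results}
The first result holds for every $M$.

\begin{theorem}[Section \ref{sec:global}]\label{thm:structure}
There is an exact sequence
\[
1\to\pi_1\PL(M)\to\tG(M)\to\mT(M)\to\pi_0\PL(M)\to1
\]
in which $\tG(M)$ is finitely presented and has image $\Gamma(M)$. The group $\mS(M)$ is simple and contains $P_0(M)$. The commutator subgroup of $\tG(M)$ is a finitely presented central extension of $\mS(M)$ by $\pi_1\PL(M)$.
\end{theorem}

As a consequence, the only obstructions to finite presentability come from the homotopy type of $\PL(M)$:

\begin{theorem}[Section \ref{sec:global}]\label{thm:main}
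\leavevmode
\begin{enumerate}[\rm(1)]
\item $\mT(M)$ is finitely presented if and only if $B\PL(M)$ is homotopy equivalent to a CW complex with finite $2$-skeleton.
\item $\mS(M)$ is finitely presented if and only if the abelian group $\pi_1\PL(M)$ is finitely generated.
\end{enumerate}
\end{theorem}

Outside dimension four, we may pass to the topological category:

\begin{corollary}[Section \ref{sec:applications}]\label{cor:top}
Suppose $n\ne4$. Then $\mS(M)$ is locally approximating and dense in $\Homeo_0(M)$. It is finitely presented if $\pi_1\Homeo(M)$ is finitely generated. Otherwise, it is not contained in any finitely presented subgroup of $\Homeo_0(M)$.
\end{corollary}

\subsection{Applications}

\subsubsection{3-manifolds}
Boyd--Bregman--Steinebrunner \cite{BBS} proved that $B\Diff(M)$ has finite type for every compact orientable $3$-manifold. On the other hand, McCullough \cite{Mc} found $3$-manifolds for which $\pi_1\Homeo(M)$ is not finitely generated. Thus the two conditions in Theorem \ref{thm:main} are different:

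\begin{theorem}[Section \ref{sec:applications}]\label{thm:3D}
Let $n=3$. Then $\mT(M)$ is finitely presented and dense in $\Homeo^+(M)$. The group $\mS(M)$ is finitely presented if $M$ is irreducible, but not if $M$ is a connected sum of three or more aspherical manifolds.
\end{theorem}

\subsubsection{Higher-dimensional manifolds}
A theorem of Bustamante--Krannich--Kupers \cite{BKK} will give:

\begin{theorem}[Section \ref{sec:applications}]\label{thm:high}
If $M$ is smooth, of even dimension $n\ge6$, and has finite fundamental group, then $\mT(M)$ and $\mS(M)$ are finitely presented.
\end{theorem}

\subsection{A connection with Higman's Embedding Theorem}
The core of the paper is Theorem \ref{thm:local}, a counterpart of Higman's theorem \cite{Hi} inside the homeomorphism group of $\R^n$. Recent preprints prove the Boone--Higman conjecture and higher versions of Higman's theorem \cite{OA,BM}. These are statements about abstract groups, which do not provide an action on a manifold, and we do not use them.

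Our method is as follows. We first show that the relations we need can be generated by iterating a single automorphism of a free group, which simulates a counter machine. We then record the successive states of the machine on a sequence of balls converging to a point. The Rips construction lets us do this in such a way that the group of germs at the limit point is itself finitely presented.

Several ingredients have a history. Adding isolated singularities to a group of homeomorphisms is the \emph{finite germ extension} of Belk--Hyde--Matucci \cite{BHM}. Presentations obtained by iterating an endomorphism were studied by Bartholdi \cite{Ba}, and encoding a sequence of homeomorphisms in finitely many is a device used by Calegari--Freedman \cite{CF}. We also rely on Mather's infinite repetition \cite{Ma} and on Thurston's fragmentation technique \cite{Th}.

Our arguments stop at finite presentability. In view of \cite{ABFPW}, we propose:

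\medskip
\noindent{\bf Problem.} Can $\Lambda$ be chosen so that $\mT(M)$ is of type $F_\infty$ whenever $B\PL(M)$ has finite type?

\section{Rational PL homeomorphisms}\label{sec:PL}

A PL map is \emph{rational} if it is affine, with rational coefficients, on each simplex of some subdivision with rational vertices. Put $C=[-1,1]^n$. A \emph{ball} in $M$ or $\R^n$ is the image of an orientation-preserving rational PL embedding of $C$. Let $P$ be the group of compactly supported rational PL homeomorphisms of $\R^n$.

Supports are closed. For a group $H$ of homeomorphisms and a ball $B$, we write $H_B$ for the subgroup of elements supported in $\Int B$. For an open set $U$, we write $H\gen U$ for the subgroup generated by the $H_B$ with $B\subset U$. We use $[a,b]=aba^{-1}b^{-1}$ and $H'=[H,H]$, and $H'_B$ means $H'\cap H_B$.

Let $\tP$ be the preimage of $P_0(M)$ in the universal cover of the identity component of $\PL(M)$. It is a central extension of $P_0(M)$ by $\pi_1\PL(M)$. By the Alexander trick, the subgroups $P_B=P(M)_B$ lift canonically to $\tP$. The following facts are proved in Appendix \ref{app}.

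\begin{proposition}\label{prop:PL}
\leavevmode
\begin{enumerate}[\rm(1)]
\item Two orientation-preserving rational PL embeddings of $C$ in a connected open subset $U$ of $M$ or $\R^n$ differ by an element of $P\gen U$.
\item For every $\epsilon>0$, the group $P_B$ is generated by the $P_D$ with $D\subset\Int B$ of diameter less than $\epsilon$.
\item $P(M)/P_0(M)\cong\pi_0\PL(M)$, and $\tP$ is the colimit of the groups $P_B$ over the poset of balls of $M$.
\item For $p\in\R^n$, the group of elements of $P$ that are trivial near $p$ is generated by $P\gen{\R^n\setminus\{p\}}$ and one further element.
\item Every finitely generated right-angled Artin group embeds in $P$.
\end{enumerate}
\end{proposition}

Since $n\ge2$, repeated use of (1) shows that finitely many disjoint balls lie in the interior of a common ball. By compactness, so do any two subsets of $M$ of sufficiently small diameter.

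\begin{lemma}\label{lem:countable}
A countable compact subset $S$ of an open set $U$ is covered by the interiors of finitely many disjoint, arbitrarily small balls in $U$.
\end{lemma}
\begin{proof}
Countable compact subsets of $\R$ are nowhere dense. Using concentric cubes in a chart, we see that each point has arbitrarily small ball neighborhoods whose boundary misses $S$. Enclose the finitely many points of maximal Cantor--Bendixson rank in disjoint balls of this kind, and apply transfinite induction to the rest of $S$.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $P\le H\le\Homeo_c(\R^n)$.
\begin{enumerate}[\rm(1)]
\item For every ball $B$ there is a homeomorphism $\iota:\R^n\to\Int B$ which agrees on each compact set with an element of $P$. It conjugates $H$ onto $H_B$ and $H'$ onto $H'_B$. If $B$ is a cube, $\iota$ may be taken to be the identity on a given smaller concentric cube.
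\item $H'$ is nonabelian and simple, and $H$ acts trivially on its homology.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) we may assume that $B$ is a cube. Apply in each coordinate an increasing, locally rational PL homeomorphism from $\R$ onto an open interval, and use Proposition \ref{prop:PL}(1).

Part (2) is a classical argument \cite{Ep}. Given $h\in H$ and a finite set $X\subset H$, choose a conjugate $h_1$ of $h$ supported far away. Then $hh_1^{-1}\in H'$ conjugates $X$ in the same way as $h$. Hence $H$ acts trivially on $H_*(H')$, the group $H'$ is perfect, and every normal subgroup $N$ of $H'$ is normal in $H$. If $1\ne g\in N$, take a ball $D$ disjoint from $gD$. Then $[a,b]=[[a,g],b]\in N$ for $a,b\in H_D$. Any two elements of $H$ can be simultaneously conjugated into $H_D$, so $N=H'$.
\end{proof}

We will use the following language throughout.

\begin{definition}[Finite model]
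A \emph{finite model} of a group $\Gamma$ is a homomorphism $E\to\Gamma$, not necessarily onto, with $E$ finitely presented. A subgroup $A\le\Gamma$ is \emph{finitely presented in $\Gamma$} if the inclusion $A\to\Gamma$ lifts to some finite model.
\end{definition}

We may always modify a finite model by adding lifts of finitely many elements, and by imposing finitely many relations that hold in $\Gamma$. Existing lifts survive these operations.

\begin{lemma}\label{lem:central}
Let $\Sigma\le\Gamma$ be perfect, with $H_2(\Sigma)$ finitely generated. Let $E\to\Gamma$ be a homomorphism which restricts to a central extension $E_0\to\Sigma$ on some $E_0\le E$. Then $\Sigma$ lifts to $E/\ncl R$ for some finite subset $R$ of the kernel.
\end{lemma}
\begin{proof}
The kernel of the surjection $E_0'\to\Sigma$ is a quotient of $H_2(\Sigma)$. Let $R$ generate it.
\end{proof}

\section{Admissible groups}\label{sec:admissible}

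In this section we introduce the class of groups we work with, and describe the effect of adding a singularity.

\begin{definition}[Admissible group]
Let $P\le H\le\Homeo_c(\R^n)$. An element $g\in H$ is \emph{almost PL} if there is a countable compact set $S(g)$ such that $g\in P\cdot H\gen U$ for every open $U\supset S(g)$. The group $H$ is \emph{admissible} if all its elements are almost PL.
\end{definition}

If $g'=h'k'$ with $h'\in P$ and $k'\in H\gen U$, then $g'U=h'U$, and $h'$ conjugates $H\gen U$ to $H\gen{g'U}$. Hence
\begin{equation}\label{eq:product}
g'\in P\cdot H\gen U,\quad g\in P\cdot H\gen{g'U}\quad\Longrightarrow\quad gg'\in P\cdot H\gen U,
\end{equation}
and also $g'^{-1}\in P\cdot H\gen{g'U}$. So the almost PL elements form a subgroup, with $S(gg')=S(g')\cup g'^{-1}S(g)$ and $S(g^{-1})=gS(g)$.

\begin{lemma}\label{lem:cut}
Let $H$ be admissible and $B$ a ball.
\begin{enumerate}[\rm(1)]
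\item If $g\in H$ is trivial near $\partial B$, then $g|_B$, extended by the identity, lies in $H_B$.
\item For $g\in H_B$ we may take $S(g)\subset\Int B$, in such a way that $g\in P_B\cdot H\gen{U\cap\Int B}$ for every open $U\supset S(g)$.
\item For every $\epsilon>0$, the group $H_B$ is generated by the $H_D$ with $D\subset\Int B$ of diameter less than $\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a ball $B^-\subset\Int B$ such that $\partial B^-$ misses $S(g)$ and $g$ is trivial near $B\setminus\Int B^-$. Given an open set $U\supset S(g)\cap B^-$, write $g=hk_1k_2$ with $h\in P$, $k_1\in H\gen{U\cap\Int B^-}$ and $k_2\in H\gen{\R^n\setminus B^-}$. Then $h$ is trivial near $\partial B^-$, and $g|_B=h|_{B^-}\,k_1$. This proves (1) and (2). Part (3) follows from (2), Lemma \ref{lem:countable} and Proposition \ref{prop:PL}(2).
\end{proof}

Say that $j\in\Homeo_c(\R^n)$ has an \emph{isolated singularity at $q$ over $H$} if, outside each neighborhood of $q$, it agrees with some element of $H$.

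\begin{lemma}\label{lem:add}
If $H$ is admissible and $j$ has an isolated singularity over $H$, then $\Lambda=\gen{H,j}$ is admissible.
\end{lemma}
\begin{proof}
Take nested balls $D_0\supset D_1\supset\cdots$ shrinking to the singularity $q$, each containing it in its interior, with $j_0=j$ supported in $\Int D_0$. Inductively write $j_{m-1}=h_mj_m$, with $h_m\in H$ and $j_m$ supported in $\Int D_m$. Then $h_m\in H_{D_{m-1}}$, so we may assume $S(h_m)\subset D_{m-1}$. The set $S=\{q\}\cup\bigcup_m j_m^{-1}S(h_m)$ is therefore countable and compact. If $U\supset S$ is open, then $j_m\in\Lambda\gen U$ for large $m$. By \eqref{eq:product} and descending induction, $j\in P\cdot\Lambda\gen U$.
\end{proof}

From now on, fix a point $p\in(-\frac12,\frac12)^n$ with algebraic coordinates such that $1,p_1,\dots,p_n$ are linearly independent over $\Q$. Let $O$ be its orbit under the orientation-preserving rational affine maps. No point of $O$ lies on a rational hyperplane, and the only rational affine map fixing $p$ is the identity. By Proposition \ref{prop:PL}(1), $P\gen U$ is transitive on $O\cap U$ for every connected open set $U$. In particular, $P$ is $2$-transitive on $O$.

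We write $H_p$ for the stabilizer of $p$, and $H^0$ for the subgroup of elements that are trivial near $p$. Fix also $\sigma\in P$ with $\sigma C\cap C=\emptyset$.

\begin{proposition}\label{prop:germ}
Let $H$ be admissible and preserve $O$. Let $j_1,\dots,j_m$ be supported in $\Int C$, fix $p$, and have an isolated singularity at $p$ over $H$. Put $J=\gen{H_p,j_1,\dots,j_m}$ and $\Lambda=\gen{H,J}$, and assume that the germs of the $j_a$ generate the group of germs of $J$ at $p$. Then $\Lambda$ is admissible and preserves $O$, and:
\begin{enumerate}[\rm(1)]
\item the elements of $J$ with trivial germ at $p$ are those of $H^0$;
\item $\Lambda$ is the quotient of $H*_{H_p}J$ by the relations $[j_a,\sigma j_b\sigma^{-1}]=1$, for $1\le a,b\le m$;
\item $\Lambda_p$ and $J$ have the same germs at $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since they all fix $p$, the elements of $J$ have isolated singularities at $p$. So they preserve $O$, and Lemma \ref{lem:add} applies. Given $j\in J$ and a ball $D$ about $p$, write $j=hj'$ with $h\in H$ and $j'$ supported in $\Int D$. As $h^{-1}(p)=j'(p)\in O\cap\Int D$, we may correct $h$ by an element of $P_D$ so that it fixes $p$. Thus
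\begin{equation}\label{eq:small}
J=H_p\cdot J_D .
\end{equation}
If $j$ is trivial near $D$, then $j=h\,(h|_D)^{-1}\in H$ by Lemma \ref{lem:cut}(1). This proves (1).

Let $E$ be the group presented in (2); it acts on $\R^n$ through $\Lambda$. By (1), $J_C$ is generated by the $j_a$ and $H^0_C$. For $x\in H^0_C$, the elements $\sigma^{\pm1}x\sigma^{\mp1}$ lie in $H^0$ and commute with $J_C$ in $J$. Therefore $J_C$ commutes with $\sigma J_C\sigma^{-1}$ in $E$. For $q\in O$, the subgroup $J^q=hJh^{-1}$ of $E$ does not depend on the choice of $h\in H$ with $h(p)=q$. By $2$-transitivity, if $q\ne q'$, then elements of $J^q$ and $J^{q'}$ commute provided they are supported close enough to $q$ and $q'$.

We claim that for each $e\in E$ there is a finite set $Z\subset O$ such that, for any neighborhoods $V_q$ of the points $q\in Z$,
\[
e=h\prod_{q\in Z}k_q,\qquad h\in H,\quad k_q\in J^q\text{ supported in }V_q .
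\]
This property persists when $Z$ is enlarged, and when $e$ is multiplied on the left by an element of $H$. Let $j\in J$. We may assume that $Z$ contains $q_0=e^{-1}(p)$, and that the $V_q$ are small and disjoint. Then $h(q_0)=p$. By \eqref{eq:small}, $j=h_1j'$ with $h_1\in H$ and $j'\in J$ supported in $hV_{q_0}$. Now $je=h_1h\,(h^{-1}j'h)\prod k_q$, and the factor $h^{-1}j'h\in J^{q_0}$ can be merged with $k_{q_0}$. This proves the claim.

Taking $p\in Z$, we obtain (3). Finally, suppose that $e$ acts trivially. Then each $k_q$ has the same germ at $q$ as $h^{-1}$, so $k_q\in H$ by (1). Hence $e\in H$, and $e=1$.
\end{proof}

\section{A locally finitely generated group}\label{sec:H}

We now enlarge $P$ twice: first to control its homology, and then to obtain finite generation. Put $\delta(x)=x/2$ and $I=[\frac78,\frac{15}{16}]^n$, so that the cubes $\delta^iI$ are disjoint. Choose $d\in P$ equal to $\delta$ on $C$, and $b\in P$ supported in $(-\frac78,\frac78)^n$ and equal to $\delta$ on $\delta C$.

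\subsection{Infinite repetitions}
For $g$ supported in $\Int I$, let $g^\infty=\prod_{i\ge0}d^igd^{-i}$. Let $G$ be the smallest group that contains $P$ and is closed under this operation.

\begin{proposition}\label{prop:G}
The group $G$ is admissible, acyclic and simple. It preserves $O$, and $G_p=G^0$. There is an algorithm which decides first-order statements over the ordered field $\R$ about the graphs of given elements of $G$.
\end{proposition}
\begin{proof}
The repetition $g^\infty$ has an isolated singularity at $0$ over $\gen{P,g}$, so $G$ is admissible by Lemma \ref{lem:add}. Since $0\notin O$, induction shows that each element of $G$ is rational affine near each point of $O$. Thus $G$ preserves $O$ and $G_p=G^0$.

Every finitely generated subgroup is conjugate into $G_I$, on which $g\mapsto g^\infty$ is a homomorphism satisfying $g=[g^\infty,d]$. A group with this property is called \emph{binate}, and is acyclic \cite{Ma,Ber}. In particular $G=G'$, which is simple.

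Each element of $G$ is named by a finite expression, from which one can compute a definition of its graph in $(\R,+,\cdot,<,2^{\Z})$. Indeed, $g^\infty(x)=\lambda^{-1}g(\lambda x)$ if $\lambda x\in I$ for some $\lambda\in2^\Z$ with $\lambda\ge1$, and $g^\infty(x)=x$ otherwise. The theory of this structure is decidable, by a theorem of van den Dries \cite{vdD}. In particular, we can also decide which expressions are legitimate.
\end{proof}

\subsection{A contraction}
For $v\in\{\pm\frac14\}^n$ let $\eta_v(x)=x/2+v$, and choose $a_v\in P$ supported in $(-\frac78,\frac78)^n$ with $a_v\delta=\eta_v$ on $C$. From the binary expansion of $p$ we can compute $v_1,v_2,\dots$ such that the maps $\mu_i=\eta_{v_1}\cdots\eta_{v_i}$ satisfy $p\in\mu_i[-\frac12,\frac12]^n$. The cubes $C_i=\mu_iC$ are nested neighborhoods of $p$ shrinking to $p$, with $C_0=C$.

Let $g_0=1,g_1,g_2,\dots$ be a computable enumeration of $G_I$. Define a homeomorphism $\varphi$ to be the identity outside $C$, to send $0$ to $p$, and to satisfy
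\[
\varphi=\mu_i\,a_{v_{i+1}}\,g_i\,\delta^{-i}\quad\text{on }\ \delta^iC\setminus\Int\delta^{i+1}C\qquad(i\ge0).
\]
These formulas agree on common boundaries. We have $\varphi(\delta^iC)=C_i$, and $\varphi$ is the identity on $I$. Outside $\delta^NC$, the map $\varphi$ agrees with
\[
\varphi_N=\prod_{i=0}^{N-1}d^ia_{v_{i+1}}g_id^{-i}\in G .
\]
We set
\[
\tau=\varphi d\varphi^{-1},\qquad\tau_0=\varphi b\varphi^{-1},\qquad H=\gen{G,\tau}.
\]
From now on, $H$ denotes this group. Observe that $\tau C_i=C_{i+1}$, that $\tau$ agrees with $\varphi_{N+1}d\varphi_{N+1}^{-1}$ outside $C_N$, and that $\tau^{-1}\tau_0\in G^0$.

\begin{proposition}\label{prop:H}
The group $H$ is admissible, preserves $O$, and satisfies $H_p=H^0\rtimes\gen\tau$. Moreover:
\begin{enumerate}[\rm(1)]
\item $H=H'\rtimes\gen\tau$, and $H_2(H')$ is finitely generated;
\item finitely generated subgroups of $H$ are recursively presented;
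\item each $H_B$ lies in a finitely generated subgroup of $H$, and each $H'_B$ in a finitely generated subgroup of $H'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Proposition \ref{prop:germ} to $G$ and $j_1=\tau_0$, noting that $J=G^0\rtimes\gen\tau$. This gives the first sentence. It also shows that $H$ is obtained from the HNN extension $\widehat H$ of $G$ along $G^0$, with stable letter $\tau$, by killing one commutator. As $G$ is perfect, $H/H'$ is infinite cyclic and generated by $\tau$.

As in the proof of Lemma \ref{lem:cut}, let $g\in G^0$ be trivial near a ball $D$ about $p$ whose boundary misses $S(g)$. Write $g\in P\cdot G\gen{\R^n\setminus\partial D}$ and discard the restrictions of the factors to $D$. With Proposition \ref{prop:PL}(4), this shows that
\begin{equation}\label{eq:zero}
G^0\text{ is generated by }G\gen{\R^n\setminus\{p\}}\text{ and one further element.}
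\end{equation}
The same proof applies to any admissible group. Since each $G_B\cong G$ is perfect, $H_1(G^0)$ is cyclic. By the Mayer--Vietoris sequence, $H_2(\widehat H)$ is cyclic, so $H_2(H)$ is finitely generated. By Lemma \ref{lem:basic}(2) and the Wang sequence, $H_2(H')$ injects into $H_2(H)$. This proves (1).

We can decide equality in $G$ and membership in $G^0$. Given $x\in G^0$, we can find $N$ such that $x$ is trivial on $C_N$, and then compute $\tau x\tau^{-1}$ using $\varphi_{N+1}$. So the presentation above is recursively enumerable, which gives (2).

For (3), fix $1\ne x\in G_I$. Then $\tau^ix\tau^{-i}=\mu_ig_ixg_i^{-1}\mu_i^{-1}$. Extend each $\eta_v|_C$ to an element of $P$. These $2^n$ elements, together with $x$ and $\tau$, generate a group containing every $g_ixg_i^{-1}$, and hence the simple group $G_I$. Conjugating, every $G_B$ lies in a finitely generated subgroup of $H$. For a large cube $B$ we have $H_B=\gen{G_B,\tau}$ by Lemma \ref{lem:basic}(1), which proves the first claim. For the second, multiply each generator by a suitable power of a fixed conjugate of $\tau$ supported far away.
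\end{proof}

We end the section with a variant of the usual calculation in Thompson's group $F$.

\begin{lemma}\label{lem:F}
Let $(t,t_0)$ be $(d,b)$ or $(\tau,\tau_0)$, and let $x,x'\in H_I$. The relations $[x,t^ix't^{-i}]=1$, for $i\ge1$, follow from five relations among $t,t_0,x,x'$ which hold in $H$.
\end{lemma}
\begin{proof}
Put $x_i=t^ix't^{-i}$, $t_1=tt_0t^{-1}$ and $e=t_0^{-1}t$. As $e$ is trivial on $tC$, it commutes with $x_1$, $x_2$ and $t_1$. Also, $x$ commutes with $t_0$ and $x_1$. These are the five relations.

If $e$ commutes with $x_i$, then $x_{i+1}=t_0x_it_0^{-1}$, and hence $x_{i+2}=t_1x_{i+1}t_1^{-1}$. By induction, $e$ commutes with every $x_i$. So $x_i=t_0^{i-1}x_1t_0^{1-i}$, which commutes with $x$.
\end{proof}

\section{Periodic presentations}\label{sec:periodic}

The aim of this section is to prove the following.

\begin{theorem}\label{thm:periodic}
Let $B$ be a ball. There are a finitely generated group $L$, an automorphism $\theta$ of $L$, a homomorphism $\psi:L\to H'$ and a finite set $R\subset\ker\psi$ such that:
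\begin{enumerate}[\rm(1)]
\item $L\rtimes_\theta\Z$ is finitely presented;
\item $H'_B$ lifts to $L/\ncl R$;
\item $L$ embeds in $P$.
\end{enumerate}
\end{theorem}

We will need two preliminary lemmas. The first is due to Maurer--Rhodes \cite{MR} for finite groups.

\begin{lemma}\label{lem:interpolation}
Let $\Sigma$ be a nonabelian simple group and $\Omega\subset\Sigma^m$ a finite set. Every function $\Omega\to\Sigma$ is given by a word in $m$ variables with constants in $\Sigma$.
\end{lemma}
\begin{proof}
Such functions form a subgroup of $\Sigma^\Omega$. For $\omega\ne\omega'$, the values at $\omega$ of those which are trivial at $\omega'$ form a nontrivial normal subgroup, hence all of $\Sigma$. By taking iterated commutators, we find a nontrivial function supported on $\omega$ alone. By simplicity again, we get all functions supported on $\omega$.
\end{proof}

The second lemma produces a reversible counter machine, using Bennett's idea of recording the history of a computation \cite{Ben}.

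\begin{lemma}\label{lem:machine}
Let $w_1,w_2,\dots$ be a computable sequence of words in a finite alphabet $A$. There are a finite set $Q$, an integer $k$, sequences $q_i\in Q$, $\nu_i\in\N^k$ and $o_i\in A\cup\{1\}$ indexed by $i\in\Z$, and a set of \emph{marked} times $i\ge0$, with the following properties. Let $\omega_i$ consist of $q_i$ and the set of vanishing coordinates of $\nu_i$. Then:
\begin{enumerate}[\rm(1)]
\item $q_{i\pm1}$, $\nu_{i\pm1}-\nu_i$, $o_{i-1}$, $o_i$, and whether $i$ is marked, depend only on $\omega_i$;
\item $o_i=1$ for $i<0$, and the words $o_0\cdots o_{i-1}$ with $i$ marked are the words $w_1\cdots w_j$ with $j\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
A counter machine reads its state and which of its counters vanish, and executes the corresponding instruction. This changes the state, adds a fixed vector to the counters, and may output a letter or a mark. Counter machines simulate Turing machines \cite{Mi}. So there is one which, started with empty counters, outputs $w_1$, a mark, $w_2$, a mark, and so on. Number its instructions $1,\dots,m-1$. Let $q(e)$ be the state reached by instruction $e$, and $q(0)$ the initial state.

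We build a new machine with two further counters $h$ and $s$. Its state always records $s$ modulo $m$, and apart from this it behaves as follows.
\begin{itemize}
\item In state \textsf{wait}: if $h>0$, decrease $h$ by one. Otherwise go to $(0,\textsf{push})$.
\item In state $(e,\textsf{push})$: if $h>0$, replace $(h,s)$ by $(h-1,s+m)$. Otherwise add $e$ to $s$ and go to $(q(e),\textsf{copy})$.
\item In state $(q,\textsf{copy})$: if $s>0$, replace $(h,s)$ by $(h+1,s-1)$. Otherwise execute the instruction $e$ prescribed by the old machine in state $q$, including its output, and go to $(e,\textsf{push})$.
\end{itemize}
At time $-j\le0$, let it be in state \textsf{wait} with $h=j$ and all other counters zero. Then (2) holds, and $\omega_i$ determines the next step.

It also determines the previous step. This is clear in state \textsf{wait}. In state $(e,\textsf{push})$, the machine has just entered this state if and only if $s=0$, and then $e$ tells us how. In state $(q,\textsf{copy})$, it has just entered this state if and only if $h=0$, and then it came from $(e,\textsf{push})$ with $e\equiv s\pmod m$.
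\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
We first achieve (1) and (2). By Proposition \ref{prop:H}, there is a finite symmetric set $A\subset H'$ with $H'_B\le\gen A$, and a computable list $w_1,w_2,\dots$ of all the words in $A$ that are trivial in $H$. Apply Lemma \ref{lem:machine}, and identify $Q$ with a subset of $H'$. Put $u_i=o_0\cdots o_{i-1}$, with $u_i=1$ for $i\le0$, and consider the tuples of words
\[
t_i=(q_i,\ d^{\nu_{i,1}},\dots,d^{\nu_{i,k}},\ u_i).
\]
Tuples are multiplied componentwise. Note that $t_{i-1}^{-1}t_{i+1}$, as a tuple of reduced words, depends only on $\omega_i$.

Recall that $P\le G\le H'$. Choose $y,y'\in P_I$ that do not commute, and let $\zeta(z)=[y,zy'z^{-1}]$. Then $\zeta(d^\nu)$ equals $[y,y']\ne1$ for $\nu=0$, and is trivial for $\nu>0$. For a tuple $s=(s_1,\dots,s_{k+2})$ of variables, set
\[
\Omega(s)=(s_1,\zeta(s_2),\dots,\zeta(s_{k+1})).
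\]
The value of $\Omega(t_i)$ in $H'$ carries the same information as $\omega_i$. By Lemma \ref{lem:interpolation}, there are a tuple $W(s)$ of words and words $V_a(s)$ for $a\in A$, all written in the entries of $\Omega(s)$ with constants in $H'$, such that in $H'$ we have
\begin{equation}\label{eq:words}
W(t_i)=t_{i-1}^{-1}t_{i+1},\qquad V_a(t_i)=\begin{cases}a&\text{if $i$ is marked,}\\1&\text{otherwise.}\end{cases}
\end{equation}

Let $X\subset H'$ be a finite set containing these constants as well as $A$, $Q$, $d$, $b$, $y$ and $y'$. Let $F$ be the free group on $X$ and two tuples $s,s'$ of variables. Define an automorphism $\theta_0$ of $F$ and a homomorphism $\psi_0:F\to H'$, both the identity on $X$, by
\[
\theta_0(s,s')=(s',\,s\,W(s')),\qquad\psi_0(s,s')=(t_0,t_1).
\]
By \eqref{eq:words}, $\psi_0\theta_0^i(s,s')=(t_i,t_{i+1})$ for all $i\in\Z$. Since $u_i=1$ in $H'$ at marked times, $\psi_0$ factors through
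\[
L_0=F\big/\ncl{\theta_0^i[s_{k+2},V_a(s)]\ :\ i\in\Z,\ a\in A}.
\]
The group $L_0\rtimes_{\theta_0}\Z$ is finitely presented, as only the relators with $i=0$ are needed.

Now impose on $L_0$ the following finitely many relations, all of which hold in $H'$:
\begin{itemize}
\item $s=t_0$ and $s'=t_1$;
\item the relations of Lemma \ref{lem:F} for $d,b,y,y'$, which imply $\zeta(d^\nu)=1$ for $\nu>0$;
\item the relations \eqref{eq:words}, for one $i$ realizing each value of $\omega_i$.
\end{itemize}
In the quotient, $\Omega(t_i)$ depends only on $\omega_i$, so \eqref{eq:words} holds for every $i$. Hence $\theta_0^i(s)=t_i$ there, and $u_i$ commutes with $A$ whenever $i$ is marked. So every $w_j$ commutes with $A$. In other words, $A$ generates a central extension of $\gen A\le H'$. Since $H'_B\cong H'$, Lemma \ref{lem:central} provides a finite set $R_0\subset\ker\psi_0$ such that $H'_B$ lifts to $\overline L=L_0/\ncl{R_0}$.

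It remains to arrange (3). By the Rips construction \cite{Ri}, there is a finitely presented $C'(1/6)$ group which surjects onto $L_0\rtimes\Z$ with finitely generated kernel. By the theorems of Wise \cite{Wi}, Agol \cite{Ag} and Haglund--Wise \cite{HW}, it has a finite-index subgroup $K$ that embeds in a finitely generated right-angled Artin group, and hence in $P$. Let $L$ be the kernel of $K\to\Z$, so that $K=L\rtimes_\theta\Z$. The map $L\to L_0$ has finitely generated kernel, and its image $L_1$ has finite index. So $L$ is finitely generated. Let $\psi$ be the composite $L\to L_0\to H'$.

The lift of the infinite simple group $H'_B$ lies in every finite-index subgroup of $\overline L$, and thus in the image of $L$. So we only need to check that the kernel of $L_1\to\overline L$ is the normal closure of a finite set. Write $L_0=F/N$ and $L_1=F_1/N$, and let $N_1$ be the normal closure in $F$ of a finite lift of $R_0$. The kernel in question is the image of $F_1\cap NN_1=N(F_1\cap N_1)$. The group $F_1/(F_1\cap N_1)$ has finite index in $F/N_1$, so it is finitely presented. Hence $F_1\cap N_1$ is the normal closure of a finite subset of $F_1$, as desired.
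\end{proof}

\section{The local group}\label{sec:local}

We can now construct the group $\Lambda$ from the introduction.

\begin{theorem}\label{thm:local}
There is an admissible group $\Lambda\ge G$ such that $\Lambda_B$ is finitely presented in $\Lambda$ for every ball $B$.
\end{theorem}

\subsection{The construction}
Take $L,\theta,\psi,R$ as in Theorem \ref{thm:periodic}. After conjugating by $P$, which only changes the ball in that theorem, we may assume that $\psi(L)$ is supported in a small ball inside $I$. Choose an embedding $\rho:L\to P_I$ supported in a second, disjoint ball, and $f\in P_I$ moving both balls off their union. Then
\[
\Psi_+(l)=\psi(l)\rho(l),\qquad\Psi_-(l)=f\Psi_+(l)f^{-1}
\]
are injective homomorphisms $L\to H_I$ with disjoint supports. Define
\[
c_\pm(l)=\prod_{i\ge0}\tau^i\,\Psi_\pm(\theta^{\pm i}l)\,\tau^{-i},\qquad\Lambda=\gen{H,c_+(L),c_-(L)}.
\]
The sets $\tau^iI\subset C_i\setminus C_{i+1}$ are disjoint and converge to $p$. So the $c_\pm$ are commuting homomorphisms, and each $c_\pm(l)$ fixes $p$ and has an isolated singularity there over $H$.

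Let $J=\gen{H_p,c_\pm(L)}$. Since the $\Psi_\pm$ are injective, $c_+(l)c_-(l')\tau^m$ has trivial germ at $p$ only if $m=0$ and $l=l'=1$. Hence the group of germs of $J$ is
\[
K^*=(L\times L)\rtimes\Z ,
\]
where $\tau^{-1}$ acts by $(\theta,\theta^{-1})$. This is the purpose of the factor $\rho$. The group $K^*$ is finitely presented: amalgamate two copies of $L\rtimes\Z$ along $\Z$, and make the generators of the two copies of $L$ commute.

Let $Y$ be a finite generating set of $L$. Proposition \ref{prop:germ} applies to $H$ and the elements $\tau_0$ and $c_\pm(y)$, for $y\in Y$. In particular, $\Lambda$ is admissible and $J/H^0\cong K^*$.

Choose endomorphisms $\Theta_\pm$ of the free group $F(Y)$ inducing $\theta^{\pm1}$. Then
\begin{equation}\label{eq:recursion}
c_\pm(y)=\Psi_\pm(y)\cdot\tau\,c_\pm(\Theta_\pm y)\,\tau^{-1}\qquad(y\in Y).
\end{equation}

\begin{lemma}\label{lem:Lpres}
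There is a finite set $R_L\subset F(Y)$ such that $L$ is presented by the relators $\Theta_\pm^ir$, for $i\ge0$ and $r\in R_L$.
\end{lemma}
\begin{proof}
The group $L\rtimes\Z$ has a presentation $\gen{Y,t\mid t^{\mp1}yt^{\pm1}=\Theta_\pm y,\ R_L}$ with $R_L\subset F(Y)$ finite. We may include in $R_L$ the words $y^{-1}\Theta_\pm\Theta_\mp y$. Then the normal closure $N$ of the stated relators is invariant under both $\Theta_\pm$, and these induce mutually inverse automorphisms of $F(Y)/N$. So $(F(Y)/N)\rtimes\Z$ has the same presentation as $L\rtimes\Z$, and $F(Y)/N=L$.
\end{proof}

\subsection{The old relations}

\begin{proposition}\label{prop:old}
Every $H_B$ is finitely presented in $\Lambda$.
\end{proposition}
\begin{proof}
Take a finite model of $\Lambda$ containing lifts of $\tau$, $\tau_0$, $f$, $\psi(y)$, $\rho(y)$ and $c_\pm(y)$, which we denote by the same symbols. Extend $\psi$, $\rho$ and $c_\pm$ to homomorphisms on $F(Y)$. Impose $[\psi(y),\rho(y')]=1$, and define $\Psi_\pm$ on $F(Y)$ by the formulas above. Let $X=\{f\}\cup\psi(Y)\cup\rho(Y)$. We also impose:
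\begin{itemize}
\item the relations of Lemma \ref{lem:F} for $\tau,\tau_0$ and all $x,x'\in X$;
\item the relations \eqref{eq:recursion}, and $[x,\tau c_\pm(y)\tau^{-1}]=1$ for $x\in X$ and $y\in Y$;
\item $c_\pm(r)=1$ for $r\in R_L$, and $\psi(r)=1$ for words $r$ representing the elements of $R$.
\end{itemize}
By the commutation relations in the second item, \eqref{eq:recursion} holds with $y$ replaced by any word. Iterating it for $r\in R_L$ and conjugating by $\tau^{-i}$, we get
\[
1=\Bigl(\prod_{j=0}^{i-1}\tau^{j-i}\Psi_\pm(\Theta_\pm^jr)\tau^{i-j}\Bigr)\cdot\Psi_\pm(\Theta_\pm^ir)\cdot\tau c_\pm(\Theta_\pm^{i+1}r)\tau^{-1}.
\]
The first and last factors commute with $X$. So $\Psi_\pm(\Theta^i_\pm r)$ is central in $\gen X$, and therefore $\psi(\Theta_\pm^ir)$ is central in $E_0=\gen{\psi(Y)}$.

Let $Z$ be the subgroup generated by these central elements; it maps trivially to $\Lambda$. By Lemma \ref{lem:Lpres}, $E_0/Z$ is a quotient of $L/\ncl R$, compatibly with the maps to $\Lambda$. Thus some $H'_B$ lifts to $E_0/Z$. By Lemma \ref{lem:central}, it is finitely presented in $\Lambda$. Conjugating, the same holds for every ball.

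Finally, let $\tau$ be supported in $\Int B$, so that $H_B=H'_B\rtimes\gen\tau$. Choose a ball $B'\supset B$ and a finite set $A\subset H'_{B'}$ with $H'_B\le\gen A$. Lift $H'_{B'}$ and $\tau$ to a finite model, and impose that $\tau$ conjugates each element of $A$ as it does in $H$. Then $H_B$ lifts.
\end{proof}

\subsection{The new relations}

\begin{proof}[Proof of Theorem \ref{thm:local}]
It suffices to treat one ball. Let $B$ be a cube containing $C$ and the supports of $\tau$ and $\sigma$ in its interior, and let $B^+$ be a larger cube. Conjugating by the map $\iota$ of Lemma \ref{lem:basic}, we see that Proposition \ref{prop:germ} presents $\Lambda_B$ as the amalgam of $H_B$ and $J_B$ along $H^0_B\rtimes\gen\tau$, modulo finitely many relations.

Lift $H_{B^+}$ to a finite model of $\Lambda$, and identify it with its lift. Add lifts $\hat c_\pm(y)$ of the $c_\pm(y)$, and impose \eqref{eq:recursion}. Say that $\hat c$ is \emph{correct} on a subset of $H^0_{B^+}$ if each $\hat c_\pm(y)$ conjugates its elements as $c_\pm(y)$ does. We claim that finitely many further relations make $\hat c$ correct on $H^0_B$.

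Cover the compact set $B\setminus\Int C_1$ by the interiors of finitely many balls $D_j\subset\Int B^+\setminus\{p\}$. By Proposition \ref{prop:H}(3), transported to slightly larger balls by Lemma \ref{lem:basic}(1), all the $H_{D_j}$ lie in the group generated by a finite set $X\subset H^0_{B^+}$. The open sets $\tau^i\Int D_j$, for $i\ge0$, cover $B\setminus\{p\}$. By Lemma \ref{lem:cut}(3) and the analog of \eqref{eq:zero} for $H_B$, after adding one element to $X$ we have
\[
H^0_B\le\bigcup_{i\ge0}N_i,\qquad N_i=\gen{\tau^jX\tau^{-j}:0\le j\le i}.
\]
Choose $m$ such that $X$ is trivial on $C_m$, and add to $X$ the elements $\tau^j\Psi_\pm(y)\tau^{-j}$ with $0\le j<m$. Then $N_i$ is trivial on $C_{m+i}$ and contains the first $m+i$ factors of each $c_\pm(l)$. Hence $c_\pm(L)$ normalizes $N_i$.

Impose that $\hat c$ is correct on $X$. Suppose it is correct on $N_i$. Then every word in the $\hat c_\pm(y)$ also conjugates $N_i$ correctly. For $x\in N_i$, equation \eqref{eq:recursion} gives
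\[
\hat c_\pm(y)\,\tau x\tau^{-1}\,\hat c_\pm(y)^{-1}=\Psi_\pm(y)\,\tau\,\bigl(\hat c_\pm(\Theta_\pm y)\,x\,\hat c_\pm(\Theta_\pm y)^{-1}\bigr)\,\tau^{-1}\Psi_\pm(y)^{-1}.
\]
The right-hand side lies in $H_{B^+}$, which injects into $\Lambda$. So $\hat c$ is correct on $\tau N_i\tau^{-1}$, and thus on $N_{i+1}$. This proves the claim.

It follows that $H^0_B$ is normal in the subgroup $\hat J$ generated by $H^0_B$, $\tau$ and the $\hat c_\pm(y)$. Each relator in a finite presentation of $K^*$ is a word in $\tau$ and the $c_\pm(y)$ which equals, in $\Lambda$, an element of $H^0_B$. Impose these equalities. Then $\hat J/H^0_B\to K^*$ is an isomorphism, and hence so is $\hat J\to J_B$. We now have lifts of $H_B$ and $J_B$ that agree on $H^0_B\rtimes\gen\tau$. After imposing the finitely many remaining relations, $\Lambda_B$ lifts.
\end{proof}

\section{The groups of a closed manifold}\label{sec:global}

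For a ball $B\subset M$ with parametrization $e:C\to B$, set $\Lambda_B=e\Lambda_Ce^{-1}$, extending by the identity. By Proposition \ref{prop:PL}(1), this does not depend on $e$, and $\Lambda_B\le\Lambda_{B'}$ whenever $B\subset B'$. Define
\[
\Gamma=\Gamma(M)=\gen{\Lambda_B:B\subset M},\qquad\tG=\tG(M)=\colim_B\Lambda_B .
\]
The group $P(M)$ permutes the $\Lambda_B$, so it normalizes $\Gamma$ and acts on $\tG$. Recall that $\mT(M)=\Gamma\cdot P(M)$ and $\mS(M)=\Gamma'$. By Theorem \ref{thm:local} and Lemma \ref{lem:basic}(1),
\begin{equation}\label{eq:localfp}
\Lambda_B\text{ is finitely presented in }\Lambda_{B^+}\text{ whenever }B\subset\Int B^+.
\end{equation}

Each $\Lambda_B$ is generated by the groups of small balls, and any two small balls lie in a common ball. Two facts follow. First, the groups of disjoint balls commute in $\tG$. Second, under the homomorphism $\tP\to\tG$ given by Proposition \ref{prop:PL}(3), an element of $\tP$ acts on $\tG$ by conjugation as its image in $P(M)$ does. In particular, all the $\Lambda_B$ are conjugate in $\tG$, and $\pi:=\pi_1\PL(M)$ has central image. Since $P\le G\le\Lambda'$, the image of $\tP$ lies in $\tG'$.

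\subsection{The exact sequence}

\begin{proposition}\label{prop:exact}
The sequence $1\to\pi\to\tG\to\Gamma\to1$ is exact, and $\Gamma\cap P(M)=P_0(M)$.
\end{proposition}
\begin{proof}
The calculation \eqref{eq:product} is valid in $\tG$, with $\tP$ in place of $P$. Starting from Lemma \ref{lem:cut}(2), we get for each $e\in\tG$ a countable compact set $S$ such that $e\in\tP\cdot\gen{\Lambda_B:B\subset U}$ for every open $U\supset S$. By Lemma \ref{lem:countable}, $S$ lies in the interior of a ball $B$. So $e=\tilde hk$ with $\tilde h\in\tP$ and $k\in\Lambda_B$. If $e$ maps into $P(M)$, then $k\in P_B$, and $e$ comes from $\tP$. This proves everything except the injectivity of $\pi\to\tG$.

For this, we construct a central extension of $\Gamma$ by $\pi$ directly. Let $U$ range over finite disjoint unions of balls; the product $P_U$ of their groups $P_B$ lifts canonically to $\tP$. Let $g\in\Gamma$, let $S(g)$ be a set as above, and suppose $S(g)\subset\Int U$. The elements of $P_0(M)$ that agree with $g$ outside a compact subset of $\Int U$ form a left coset of $P_U$. Its preimage in $\tP/P_U$ is a $\pi$-torsor, and for $V\subset U$ the projection $\tP/P_V\to\tP/P_U$ identifies the two torsors. The $U$ that contain a given countable compact set in their interior are directed downwards, and any two such sets are contained in a third. So we obtain a $\pi$-torsor $T_g$ which depends only on $g$.

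If $\Int U\supset S(g')\cup g'^{-1}S(g)$ and $\tilde h'P_U\in T_{g'}$, then $\tilde h'$ conjugates $P_U$ to $P_{g'U}$. Hence the formula
\[
\tilde hP_{g'U}\cdot\tilde h'P_U=\tilde h\tilde h'P_U
\]
defines a product $T_g\times T_{g'}\to T_{gg'}$, which is compatible with shrinking $U$ and is associative. Thus $\Gamma^\sharp=\bigsqcup_gT_g$ is a central extension of $\Gamma$ by $\pi$, and it contains $\tP$.

For $g\in\Lambda_B$, we may take $U\subset\Int B$ and use the canonical lift of an element of $P_B$. This gives compatible homomorphisms $\Lambda_B\to\Gamma^\sharp$, and so a homomorphism $\tG\to\Gamma^\sharp$. The composite $\tP\to\tG\to\Gamma^\sharp$ is the inclusion, and we are done.
\end{proof}

\begin{proposition}\label{prop:simple}
$\mS(M)$ is simple.
\end{proposition}
\begin{proof}
Let $N\ne1$ be normal in $\Gamma'$, and let $D$ be a ball displaced by an element of $N$. As in Lemma \ref{lem:basic}, $N$ contains $[\Lambda_D',\Lambda_D']=\Lambda'_D$. If $D_1$ is a ball disjoint from $D$, then $\Gamma=\Gamma'\Lambda_{D_1}$, because all the $\Lambda_B$ are conjugate. So $N$ contains the normal closure of $\Lambda'_D$ in $\Gamma$. Modulo this normal closure, every $\Lambda_B$ is abelian. Since any two small balls lie in a common ball, the quotient is abelian. Hence $N=\Gamma'$.
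\end{proof}

\subsection{Finite presentations}

\begin{proposition}\label{prop:fp}
$\tG$ is finitely presented.
\end{proposition}
\begin{proof}
A retract of a finitely presented group is finitely presented, so it suffices to lift $\tG$ to a finite model of itself. Choose finitely many pairs of balls $B_i^-\subset\Int B_i$ such that any two points of $M$ lie in a common $\Int B_i^-$. By \eqref{eq:localfp}, there is a finite model $E$ of $\tG$ with lifts $s_i:\Lambda_{B_i}\to E$.

Cover each $B_i^-\cap B_j^-$ by the interiors of finitely many balls $D\subset\Int B_i\cap\Int B_j$. By \eqref{eq:localfp}, each $\Lambda_D$ lies in a finitely generated subgroup of $\Lambda_{D^+}$, for a slightly larger ball $D^+\subset B_i\cap B_j$. So finitely many relations ensure that $s_i=s_j$ on all these $\Lambda_D$.

Call a ball \emph{small} if its diameter is less than a sufficiently small fixed constant. Then any two small balls lie in a common $B_i^-$. Moreover, for small $D$, the restriction $s_D$ of $s_i$ to $\Lambda_D$ is the same for all $i$ with $D\subset B_i^-$. If $D$, $D'$ and $hD$ are small, where $h\in P_{D'}$, a calculation in a single $\Lambda_{B_i}$ gives
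\begin{equation}\label{eq:conj}
\hat h\,s_D(x)\,\hat h^{-1}=s_{hD}(hxh^{-1})\qquad(x\in\Lambda_D),
\end{equation}
where $\hat h=s_{D'}(h)$. Every $h\in P_0(M)$ is a product of such elements. So there is $\hat h\in E$ for which \eqref{eq:conj} holds for all $D$ that are sufficiently small, depending on $h$.

Given any ball $B$, choose $h\in P_0(M)$ with $hB$ small, and put $s_B(x)=\hat h^{-1}s_{hB}(hxh^{-1})\hat h$. This is a homomorphism $\Lambda_B\to E$ which restricts to $s_D$ for every sufficiently small $D\subset B$. By Lemma \ref{lem:cut}(3), the $s_B$ are therefore lifts, and are compatible with inclusions. Together, they lift $\tG$.
\end{proof}

\begin{proposition}\label{prop:derived}
$\tG'$ is finitely presented.
\end{proposition}
\begin{proof}
As a colimit, $\tG$ has a presentation in which each generator is attached to a ball, and the generators in any one relator are attached to balls contained in a common ball. Being finitely presented, $\tG$ is a retract of the group $\gen{X\mid R}$ given by a finite part of this presentation. Choose balls $B_1,\dots,B_m$ so that each element of $X\cup R$ belongs, in this sense, to some $B_i$. Choose pairwise disjoint balls $D_i$ with $D_i\cap B_i=\emptyset$.

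Each $\Lambda_D$ surjects onto the finitely generated abelian group $A=\tG/\tG'$. Using elements with disjoint supports, we find finitely generated abelian subgroups $A_i\le\Lambda_{D_i}$ that surject onto $A$. Let $W$ be generated by $X$ and $\mathcal A=\prod A_i$, subject to $[x,A_i]=1$ whenever $x$ belongs to $B_i$. There is a natural map $W/\ncl R\to\tG$, and it still has a section. Let $W_0$ be the kernel of $W\to A$. Then $\tG'$ is a retract of $W_0/\ncl R$, where the normal closure is taken in $W$.

Each $r\in R$ is centralized in $W$ by some $A_i$, and $W=W_0A_i$. So $R$ has the same normal closure in $W_0$ as in $W$, and it remains to show that $W_0$ is finitely presented.

The group $W$ is the amalgam over $\mathcal A$ of the finitely presented groups $W_x=\gen{x,\mathcal A}$, for $x\in X$. As $\mathcal A$ surjects onto $A$, Bass--Serre theory shows that $W_0$ is the amalgam of the groups $W_x\cap W_0$ over the finitely generated group $\mathcal A\cap W_0$. Some $A_i$ is central in $W_x$, and $(W_x\cap W_0)\times A_i\to W_x$ is onto, with finitely generated abelian kernel. Hence this product is finitely presented, and so is its factor $W_x\cap W_0$.
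\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Combine Propositions \ref{prop:PL}(3), \ref{prop:exact}, \ref{prop:simple}, \ref{prop:fp} and \ref{prop:derived}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The quotient of a finitely presented group by a central subgroup is finitely presented if and only if that subgroup is finitely generated. This gives (2).

For (1), either condition implies that $\Pi=\pi_0\PL(M)$ is finitely presented, since $\Gamma$ is finitely generated. So let $\Pi=F/\ncl{r_1,\dots,r_m}$, with $F$ free of finite rank. Lift $F\to\Pi$ to $P(M)$, and choose $\gamma_j\in\tP$ over the image of $r_j$. These choices define a map $K\to B\PL(M)$ from the presentation complex, which is an isomorphism on $\pi_1$. The group $\pi_2(K)$ consists of the identities among the relators. Its image $N$ in $\pi_2B\PL(M)=\pi$ therefore consists of the products $\prod_i(w_i\cdot\gamma_{j_i})^{\epsilon_i}$ for which $\prod_iw_ir_{j_i}^{\epsilon_i}w_i^{-1}=1$ in $F$. By Wall's criterion \cite[Theorem A]{Wa}, $B\PL(M)$ has finite $2$-skeleton up to homotopy if and only if $\pi_2(B\PL(M),K)=\pi/N$ is a finitely generated $\Pi$-module.

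Now consider the finitely presented group
\[
E=(\tG\rtimes F)\big/\ncl{\gamma_1^{-1}r_1,\dots,\gamma_m^{-1}r_m},
\]
which surjects onto $\mT(M)$. The elements $\gamma_j^{-1}r_j$ centralize $\tG$. So their normal closure consists of the elements
\[
\prod_iw_i(\gamma_{j_i}^{-1}r_{j_i})^{\epsilon_i}w_i^{-1}=\Bigl(\prod_i(w_i\cdot\gamma_{j_i})^{\epsilon_i}\Bigr)^{-1}\prod_iw_ir_{j_i}^{\epsilon_i}w_i^{-1},\qquad w_i\in F,
\]
and it meets $\tG$ in $N$. Thus $E$ is an extension of $\Pi$ with kernel $\tG/N$, and the kernel of $E\to\mT(M)$ is $\pi/N$. Hence $\mT(M)$ is finitely presented if and only if $\pi/N$ is a finitely generated $\Pi$-module.
\end{proof}

\section{Proofs of the applications}\label{sec:applications}

We will use the following comparison results; see \cite[Essay V]{KS}, \cite{BL} and \cite[Section 1]{BBS}. If $n\le3$, the groups $\Diff^+(M)$, $\PL(M)$ and $\Homeo^+(M)$ are weakly equivalent. If $n\ge5$, the homotopy quotient $\Homeo^+(M)/\PL(M)$ has finitely many components and finite homotopy groups. If in addition $M$ is smooth, $\PL(M)/\Diff^+(M)$ has finite $\pi_0$ and $\pi_1$.

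\begin{proof}[Proof of Corollary \ref{cor:top}]
A homeomorphism supported in the interior of a ball $B$ is isotopic to the identity there, by the Alexander trick. It is therefore a limit of PL homeomorphisms supported in $\Int B$; see \cite{Mo} for $n\le3$ and \cite[Essay I, Theorem 4.1]{KS} for $n\ge5$. By Lemma \ref{lem:rational}, it is a limit of elements of $P_B\le\mS(M)$. Such homeomorphisms generate $\Homeo_0(M)$ \cite{EK}, so $\mS(M)$ is dense.

The map $\pi\to\pi_1\Homeo(M)$ has finite kernel and cokernel, so the second claim follows from Theorem \ref{thm:main}. Finally, let $\Delta$ be finitely presented, with $\mS(M)\le\Delta\le\Homeo_0(M)$, and let $\widetilde\Delta$ be its preimage in the universal cover. Then $\widetilde\Delta'\cap\pi_1\Homeo(M)$ is a quotient of $H_2(\Delta)$, and so is finitely generated. But $\widetilde\Delta'$ contains the canonical lifts of the perfect groups $\Lambda_B'\ge P_B$, and hence the image of $\pi$. So $\pi_1\Homeo(M)$ is finitely generated.
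\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:intro} and \ref{thm:3D}]
Since $\mT(M)$ meets every component of $\Homeo^+(M)$, it is dense by Corollary \ref{cor:top}. It is finitely presented because $B\Diff(M)$, and thus its finite cover $B\Diff^+(M)$, has finite type \cite{BBS}. If $M$ is irreducible, then $\Diff_0(M)$ has the homotopy type of a compact Lie group (see the account in \cite[Section 1]{BBS}), so $\pi$ is finitely generated. If $M$ is a connected sum of at least three aspherical manifolds, then $\pi$ is not finitely generated \cite{Mc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
By \cite[Theorem A]{BKK}, $\pi_0\Diff(M)$ is finitely presented and $\pi_1\Diff(M)$ is finitely generated. By the comparison above, the same holds for $\PL(M)$. So both conditions of Theorem \ref{thm:main} are satisfied.
\end{proof}

\appendix
\section{Tools from PL topology}\label{app}

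Here we prove Proposition \ref{prop:PL}. We refer to \cite{RS} for background. A \emph{PL family} $(F_t)_{t\in[0,1]^k}$ is a PL homeomorphism of $M\times[0,1]^k$ preserving the second coordinate. For compactly supported families on $\R^n$, replace $M$ by a large cube.

\begin{lemma}\label{lem:rational}
Let $f:X\to Y$ be a PL homeomorphism of compact rational polyhedra, which is rational on a rational subpolyhedron $X_0$. Then $f$ is PL isotopic, relative to $X_0$, to an arbitrarily close rational PL homeomorphism. If $f$ is a PL family, the isotopy may be chosen through PL families.
\end{lemma}
\begin{proof}
Choose rational triangulations of $X$ and $Y$ in which $f|_{X_0}$ is simplicial, and subdivisions of them in which $f$ is simplicial. For a vertex $v$ of the subdivision of $X$, consider the pairs $(v',w')$ in the open rational simplices containing $v$ and $f(v)$. Require $w'=f(v')$ if $v\in X_0$ and, in the case of a family, that $v'$ and $w'$ have the same parameter. These pairs form an open subset of a rational affine space, so there is a rational one near $(v,f(v))$. Moving all the vertices in this way gives new subdivisions, and a rational simplicial isomorphism between them.

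For the isotopy, triangulate the products of the subdivisions with $[0,1]$ without new vertices, and move only the vertices at level $1$.
\end{proof}

We now recall Thurston's fragmentation \cite{Th}, which works equally well for PL maps. Let $F$ be a rational PL family. Take small balls $D_1,\dots,D_N$ and a rational PL partition of unity $\chi_i$ subordinate to their interiors. For a tuple $\mathbf t=(t_1,\dots,t_N)$ of rational parameters, put
\[
u_{\mathbf t}=\sum_i\chi_it_i,\qquad F^{\mathbf t}(x)=F_{u_{\mathbf t}(x)}(x).
\]
Since $F$ is bi-Lipschitz, the map $x\mapsto F_{u(x)}(x)$ is injective, and hence a homeomorphism, whenever $u$ has small enough Lipschitz constant. So $F^{\mathbf t}$ is a rational PL homeomorphism if the $t_i$ are close enough to one another. If two such tuples differ only in the $i$-th entry, then
\[
\kappa(\mathbf t,\mathbf t')=(F^{\mathbf t})^{-1}F^{\mathbf t'}\in P_{D_i}.
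\]
This element is trivial if $D_i$ misses the support of $F$. For nearby $s$ and $s'$, changing $(s,\dots,s)$ into $(s',\dots,s')$ one entry at a time expresses $F_s^{-1}F_{s'}$ as a product of such elements. By subdividing $[0,1]$, we conclude:

\begin{lemma}\label{lem:frag}
The end of a rational PL isotopy starting at the identity, with compact support in an open set $U$, is a product of elements of groups $P_D$ with $D\subset U$ arbitrarily small.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:PL}]
Part (1) follows from the PL disc theorem \cite[Chapter 3]{RS} and Lemmas \ref{lem:rational} and \ref{lem:frag}. For (2), apply Lemma \ref{lem:frag} to the Alexander isotopy. The two lemmas also give $P(M)/P_0(M)\cong\pi_0\PL(M)$.

Consider the map $\colim P_B\to\tP$. By Lemma \ref{lem:rational}, an element of $\tP$ is represented by a rational isotopy $F$. Fragment it as above, always increasing the entries. The canonical lift of $\kappa(\mathbf t,\mathbf t')$ is given by the path of functions $\min(\max(u_{\mathbf t},\lambda),u_{\mathbf t'})$, for $\lambda\in[0,1]$. These paths concatenate to a path from $0$ to $1$ in the space of PL functions $M\to[0,1]$ with small Lipschitz constant. This space is contractible, via $u\mapsto\min(u,\lambda)$. So the product of the lifts is the class of $F$, and the map is surjective.

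Suppose now that $g_1\cdots g_m$, with $g_j\in P_{B_j}$, is trivial in $\tP$. The Alexander isotopies of the $g_j$ concatenate to a null-homotopic loop, which extends to a rational family $F$ over $[0,1]^2$. Choose the $D_i$ so small that any two lie in a common ball, and that those meeting the support of the $j$-th isotopy lie in $B_j$.

Regard each $\kappa(\mathbf t,\mathbf t')$ as an element of the colimit. These elements are multiplicative for successive changes of a single entry. Changing two different entries in either order gives the same product, because both products can be computed in one ball. Hence, among nearby tuples, the product along a sequence of changes depends only on its endpoints. Applied to constant tuples, this assigns to each edge of a fine triangulation of $[0,1]^2$ an element of the colimit, with trivial product around each triangle. So the product around the boundary is trivial. Along the $j$-th isotopy, all nontrivial factors come from balls in $B_j$, and their product is $g_j$. Thus $g_1\cdots g_m=1$ in the colimit, which proves (3).

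For (4), Lemmas \ref{lem:rational} and \ref{lem:frag} show that the quotient by $P\gen{\R^n\setminus\{p\}}$ injects into the group of components of the compactly supported PL homeomorphism group of $\R^n\setminus\{p\}$. By isotopy extension and the Alexander trick, the latter is a quotient of $\pi_1(PL_n)$, where $PL_n$ is the simplicial group of germs at a point. Finally, $\pi_1(PL_n)\cong\pi_1(O(n))$ is cyclic \cite[Essay V, \S5]{KS}.

For (5), compare \cite{CR}. By Kim--Koberda \cite{KK}, it suffices to treat the right-angled Artin group whose generators are the vertices of a finite tree, two of them commuting if they are not adjacent. Draw rational polygonal circles in a square, so that two of them cross if the corresponding vertices are adjacent, and are disjoint otherwise. Put three punctures in each complementary region, and take rational PL Dehn twists supported in thin annuli about the circles. Twists about disjoint circles commute. By Koberda's theorem \cite{Ko}, sufficiently high powers of the twists satisfy no further relations, even in the mapping class group of the punctured square. This settles the case $n=2$, and iterated suspension gives the general case.
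\end{proof}

\end{document}
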